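\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hb}{\overline H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The rate of homogenization of geometric motions]{Upper and lower bounds on the rate of stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Armstrong and Cardaliaguet proved that degenerate quasilinear Hamilton-Jacobi equations with a positively homogeneous, possibly nonconvex Hamiltonian homogenize in random media with a finite range of dependence, with an error $O(\ep^\alpha)$ for every $\alpha<\frac1{90}$. We obtain the exponent $\frac14$, up to logarithms, for all the geometric motions and all the semilinear equations in their class, and the exponent $\frac18$ for the entire class. We also construct a first-order geometric motion in the class, in each dimension $d\geq4$, for which every exponent larger than $\frac13$ fails.
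\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and summary of results}
This paper concerns the error made when the random equation
\begin{equation}\label{e.pde}
\partial_tu^\ep-\ep\tr\left(A\left(Du^\ep,\frac x\ep\right)D^2u^\ep\right)+H\left(Du^\ep,\frac x\ep\right)=0
\end{equation}
is replaced by its homogenized limit
\begin{equation}\label{e.hom}
\partial_tu+\Hb(Du)=0.
\end{equation}
The matrix $A\geq0$ sees only the direction of the gradient, and $H$ is positively homogeneous of degree $p\geq1$. No convexity is assumed. The model case is forced mean curvature motion.

For coefficients with a finite range of dependence, homogenization was proved by Armstrong and Cardaliaguet~\cite{AC}, with any exponent below $\frac1{90}$. Their estimate for the random fluctuations has the central limit exponent $\frac12$, so one may ask whether the full error is of order $\ep^{1/2}$. We show that it is not. For geometric motions, and also for semilinear equations, the best exponent valid for all admissible media lies between $\frac14$ and $\frac13$. We do not determine it. For equations which have both $p>1$ and a gradient-dependent diffusion, we obtain only the exponent $\frac18$.

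The exponent $\frac14$ arises as follows. In a ball of microscopic radius $R$ there are solutions within about $R^{1/2}$ of any given plane. If influence travels at an essentially bounded speed, a solution touched by a paraboloid of opening $\kappa$ must satisfy~\eqref{e.hom} up to $\kappa R+R^{-1/2}$, that is, up to $\kappa^{1/3}$. Over a time $N=\ep^{-1}$ this costs $\kappa^{-1}+N\kappa^{1/3}$, whose minimum is of order $N^{3/4}$. The main obstacle is the speed of influence, since $A$ is singular where the gradient vanishes. We overcome it with a comparison principle (Proposition~\ref{p.tilt}) whose error is linear in the perturbation of the gradient, up to logarithms. We also need a fluctuation estimate which remains effective for small gradients.

\subsection{Assumptions and statement of the rates}\label{s.assume}
The hypotheses are those of~\cite{AC}. Fix $p\geq1$ and $0<c_0\leq C_0$. We assume that $A=\frac12\sigma\sigma^T$, where $\sigma\in C^1(\partial B_1\times\Rd;\R^{d\times d'})$ satisfies $|\sigma|+|D_x\sigma|+|D_\xi\sigma|\leq C_0$ and is extended to be $0$-homogeneous in $\xi$. The Hamiltonian is $C^1$ for $\xi\neq0$ and, for $t\geq0$,
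\[
H(t\xi,x)=t^pH(\xi,x),\qquad c_0|\xi|^p\leq H\leq C_0|\xi|^p,\qquad |D_xH|+|\xi||D_\xi H|\leq C_0|\xi|^p.
\]
We impose the Lions--Souganidis condition: there are $\theta_0,\kappa_0>0$ and a function $\omega_0(R)\to\infty$ such that, whenever $|\xi|\geq R\geq1$ and $|\xi'-\xi|<\kappa_0$, we have at $(\xi',x)$
\begin{multline}\tag{LS}
\theta_0(1-2\theta_0)H^2-(1+\kappa_0)^3|\sigma|^2|D_x\sigma|^2|\xi|^2\\
-\theta_0(1+\kappa_0)^2|\sigma|^2|\xi|\big(|D_xH|+\kappa_0|D_\xi H|\big)\geq\omega_0(R).
\end{multline}
It is used only through the Lipschitz estimate recalled in Appendix~\ref{s.app}. We refer to $(d,d',p,c_0,C_0,\theta_0,\kappa_0,\omega_0)$ as the \emph{data}.

Let $\Omega$ be the set of such pairs $\omega=(\sigma,H)$, and let $\F(U)$ be the $\sigma$-algebra generated by their values at points $x\in U$. A probability measure $\P$ on $(\Omega,\F(\Rd))$ is \emph{admissible} if it is invariant under translations of $\Rd$ and if $\F(U)$ and $\F(V)$ are independent whenever $\dist(U,V)\geq1$. We distinguish three cases:
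\begin{itemize}
\item[(S)] almost surely, $A$ does not depend on the gradient;
\item[(G)] $p=1$;
\item[(Q)] no further assumption.
\end{itemize}

\begin{theorem}\label{t.upper}
Let $\P$ be admissible and let $\Hb$ be its effective Hamiltonian. For $L,R,T\geq1$ there is $C(\mathrm{data},L,R,T)$ such that, almost surely, the following holds for all sufficiently small $\ep$. If $u^\ep$ and $u$ are $L$-Lipschitz solutions of~\eqref{e.pde} and~\eqref{e.hom} on $\Rd\times[0,T]$ with the same initial data, then
\[
\sup_{B_R\times[0,T]}|u^\ep-u|\leq C\begin{cases}
(\ep|\log\ep|)^{1/4}&\text{in case \textup{(S)}},\\
(\ep|\log\ep|^7)^{1/4}&\text{in case \textup{(G)}},\\
(\ep|\log\ep|^7)^{1/8}&\text{in case \textup{(Q)}}.
\end{cases}
\]
\end{theorem}

The Lipschitz hypothesis is the one made in~\cite{AC}. It holds for bounded $C^{1,1}$ initial data~\cite[Section A.5]{AC}. Theorem~\ref{t.main} below adds an exponential tail bound and improves the regularity $\Hb\in C^{0,2/7-}_{\mathrm{loc}}$ found in~\cite{AC}.

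\begin{theorem}\label{t.lower}
Let $d\geq4$ and let $\varpi$ be a positive function with $\varpi(\ep)\to0$ as $\ep\to0$. There are an admissible $\P$, with $p=1$ and $A=0$, and a deterministic sequence $\ep_n\to0$ such that the solutions of~\eqref{e.pde} and~\eqref{e.hom} with initial data $|x_1|+x_d$ satisfy, almost surely,
\[
u^{\ep_n}(0,1)-u(0,1)\geq\varpi(\ep_n)\,\ep_n^{1/3}\qquad\text{for every }n.
\]
\end{theorem}

\subsection{Examples}
Case (G) contains forced mean curvature motion, for which $A(e)=I-e\otimes e$ and $H=a(x)|\xi|$, under (LS). It also contains the anisotropic and spatially varying versions of this motion. Case (S) contains all first-order equations of the class, as well as $\partial_tu^\ep-\ep\Delta u^\ep+H(Du^\ep,x/\ep)=0$ for nonconvex $H$ and any $p>1$. The example of Theorem~\ref{t.lower} belongs to both cases.

\subsection{Earlier work}
The first error estimates in random media were proved under convexity assumptions in~\cite{ACS,AC15}, by martingale methods which go back to Kesten~\cite{K}. Without convexity, homogenization can fail in stationary ergodic media~\cite{Z,FS}. The method of~\cite{AC} was extended to first-order Hamiltonians with star-shaped sublevel sets by Feldman and Souganidis~\cite{FS}, and to planar curvature flow with positive forcing by Feldman~\cite{Fe}. Davini, Saona and Ziliotto~\cite{DSZ} treat a different class of nonconvex equations, which come from oriented differential games.

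The best previous rate for curvature-driven motions in random media that we know of is due to Fischer and Ingmanns~\cite{FI}. They obtain $\ep^{1/9-}$ for arrival times, for statistically isotropic media and almost every value of a constant added to the forcing. They allow impenetrable obstacles, which we do not. Theorem~\ref{t.upper} requires neither isotropy nor a generic forcing.

In periodic media, condition (LS) originates in~\cite{LS}, and Jang~\cite{J} proved the rate $\ep^{1/8}$ for forced mean curvature motion. For periodic first-order equations, Capuzzo-Dolcetta and Ishii~\cite{CDI} proved the rate $\ep^{1/3}$, and Cooperman~\cite{Co} gave nonconvex examples with error at least $c\ep^{1/2}$.

We take from~\cite{AC} the planar metric problem, localization in sublevel sets, the use of Azuma's inequality, and the approximate additivity of the means. Testing against paraboloids on an intermediate scale follows Caffarelli and Souganidis~\cite{CS}, and the last step is the doubling argument of Crandall and Lions~\cite{CL}. Other local comparison principles for curvature flows appear in~\cite{AC,GK,Fe}.

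\subsection{Notation}
We write $F[w]:=-\tr(A(Dw,x)D^2w)+H(Dw,x)$ and $\langle x\rangle:=(1+|x|^2)^{1/2}$. Differential inequalities are meant in the viscosity sense~\cite{CIL}. Where the gradient vanishes, subsolutions are tested with the lower semicontinuous envelope of $F$ and supersolutions with the upper one. We use the standard fact that parabolic viscosity inequalities persist at the terminal time.

The constants $C,c>0$ depend only on the data and on a number $L\geq1$ which bounds the slopes. Numbered constants are fixed within a proof. Throughout, $0<\mu\leq C_0L^p$, and
\[
s:=\mu^{1/p},\qquad b_0:=1+s^{2-p},\qquad b:=b_0\log(2+1/s),\qquad \ell:=b/s.
\]
We set $L_\mu:=\mu$ if $p=1$ and $L_\mu:=1$ if $p>1$. Note that
\begin{equation}\label{e.b}
b\geq c,\qquad \ell\geq c(1+s^{1-p}),\qquad b\mu\leq C,\qquad \mu\leq CL_\mu.
\end{equation}
For a \emph{regular} set $S$ (see Appendix~\ref{s.app}), $m_\mu(\cdot,S)$ denotes the nonnegative solution of the metric problem $F[m]=\mu$ in $\Rd\setminus S$, $m=0$ on $S$. Its Lipschitz constant is at most $CL_\mu$.

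\subsection{Outline}
Section~\ref{s.over} reduces the upper bound to three propositions. Sections~\ref{s.fluct} and~\ref{s.mean} treat the fluctuations and the mean of the planar metric problem, and Section~\ref{s.time} treats the time-dependent problem. Theorem~\ref{t.lower} is proved in Section~\ref{s.lower}. Appendix~\ref{s.app} states the results of~\cite{AC} that we use.

\section{Overview of the proof of Theorem~\ref{t.upper}}\label{s.over}

\subsection{The main estimate}
We work in microscopic variables, on a scale $N\geq3$. Put
\[
(\alpha,\Lambda):=(\tfrac14,1)\ \text{in (S)},\qquad(\tfrac14,\log N)\ \text{in (G)},\qquad(\tfrac18,\log N)\ \text{in (Q)}.
\]

\begin{theorem}\label{t.main}
Let $\P$ be admissible. Then $\Hb$ satisfies~\eqref{e.modulus} below. Moreover, for $N\geq3$ and $\lambda\geq\log N$, the following holds on an event of probability at least $1-e^{-\lambda}$. If $T_0\leq N$ and $v,\bar v$ are $L$-Lipschitz solutions of $\partial_tv+F[v]=0$ and $\partial_t\bar v+\Hb(D\bar v)=0$ on $\Rd\times[0,T_0]$ with the same initial data, then
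\[
\frac1N\sup_{B_N\times[0,T_0]}|v-\bar v|\leq C\left(\frac{\lambda\Lambda^6}N\right)^\alpha.
\]
\end{theorem}

\subsection{The ingredients}
The first ingredient provides solutions close to planes. It is proved in Section~\ref{s.mean}, where $\Hb$ is defined as in~\cite{AC}.

\begin{proposition}\label{p.planar}
We have $c_0|\xi|^p\leq\Hb(\xi)\leq C_0|\xi|^p$. Let $0<|\xi|\leq L$, $\mu=\Hb(\xi)$, $R\geq1$ and $\lambda\geq\log(2+R+1/\mu)$. With probability at least $1-e^{-\lambda}$, the function $m=m_\mu(\cdot,\{x\cdot\xi\leq-R|\xi|\})$ satisfies
\[
\osc_{x\in B_R}\big(m(x)-\xi\cdot x\big)\leq C\big(1+\sqrt{bsR\lambda}\big).
\]
\end{proposition}

The other two are proved in Section~\ref{s.time}.

\begin{proposition}\label{p.modulus}
If $|\xi|,|\xi'|\leq L$ and $r=|\xi-\xi'|>0$, then
\begin{equation}\label{e.modulus}
|\Hb(\xi)-\Hb(\xi')|\leq C\begin{cases}r&\text{in \textup{(S)}},\\ r\log^2(2+1/r)&\text{in \textup{(G)}},\\ r^{1/2}\log(2+1/r)&\text{in \textup{(Q)}}.\end{cases}
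\end{equation}
\end{proposition}

\begin{proposition}\label{p.consist}
For $N\geq3$ and $\lambda\geq\log N$, the following holds on an event of probability at least $1-e^{-\lambda}$. Let $\kappa\in[N^{-1},1]$ be such that $\eta:=(\kappa\lambda\Lambda^6)^{\alpha/(1-\alpha)}\leq1$. Let $v$ be an $L$-Lipschitz solution of $\partial_tv+F[v]=0$ on $\Rd\times[t_0-\eta/\kappa,t_0]$. Suppose that $|x_0|\leq N^3$, $|\xi|\leq L$, $\tau\in\R$ and, for one choice of sign,
\[
\pm\big(v(x_0+x,t_0+t)-v(x_0,t_0)-\xi\cdot x-\tau t\big)\leq\kappa(|x|^2+t^2)
\]
on $\Rd\times[-\eta/\kappa,0]$. Then, with the same sign, $\pm(\tau+\Hb(\xi))\leq C\eta$.
\end{proposition}

\subsection{Proof of Theorems~\ref{t.main} and~\ref{t.upper}}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\eta:=(\lambda\Lambda^6/N)^\alpha\geq N^{-1/4}$. Since $|v-\bar v|\leq2LN$, we may assume that $\eta\leq1$ and that $N$ is large. Set $\kappa:=1/(N\eta)$, so that $\eta=(\kappa\lambda\Lambda^6)^{\alpha/(1-\alpha)}$. We work on the event of Proposition~\ref{p.consist}, with $L+1$ in place of $L$.

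Suppose that $\pm(v-\bar v)>C_2N\eta$ somewhere in $B_N\times[0,T_0]$. The function
\[
\pm\big(v(x,t)-\bar v(y,t')\big)-\frac\kappa2\big(|x-y|^2+|t-t'|^2\big)-\frac{\langle x\rangle}N-C_1\eta t
\]
attains its maximum at a point $(x_0,y_0,t_0,t_0')$, and the maximum is at least $(C_2-C_1)N\eta-2$. The Lipschitz bounds give
\[
|x_0-y_0|\leq LN\eta,\qquad|t_0-t_0'|\leq2LN\eta,\qquad|x_0|\leq CN^2\leq N^3.
\]
Since the initial data agree, the maximum is at most $L(t_0+t_0'+|x_0-y_0|)$. Taking $C_2$ large in terms of $C_1$ and $L$, we get $t_0,t_0'>N\eta\geq\eta/\kappa$.

Put $\xi_0:=\pm\kappa(x_0-y_0)$ and $\tau:=\pm(\kappa(t_0-t_0')+C_1\eta)$. The equation for $\bar v$ gives $\pm(\tau+\Hb(\xi_0))\geq C_1\eta$. Freezing $(y_0,t_0')$ and using $N^{-1}\leq\kappa$, we see that Proposition~\ref{p.consist} applies with $\xi:=\xi_0\pm N^{-1}x_0/\langle x_0\rangle$. By~\eqref{e.modulus}, $|\Hb(\xi)-\Hb(\xi_0)|\leq CN^{-1/3}\leq C\eta$. Hence $\pm(\tau+\Hb(\xi_0))\leq C\eta$, a contradiction if $C_1$ is large.
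\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.upper}]
By the Borel--Cantelli lemma, the event of Theorem~\ref{t.main} with $N=2^k$ and $\lambda=\log N$ almost surely occurs for all large $k$. Given $\ep$, choose the least such $N$ which exceeds $\max\{R,T\}/\ep$. Apply the theorem to $\ep^{-1}u^\ep(\ep x,\ep t)$ and $\ep^{-1}u(\ep x,\ep t)$.
\end{proof}

\section{Fluctuations of the metric problem}\label{s.fluct}

For fixed $\mu$, the next estimate is~\cite[Corollary 3.2]{AC}. We need a better dependence on $\mu$, so we give a full proof.

\begin{proposition}\label{p.fluct}
Let $|e|=1$ and $m=m_\mu(\cdot,\{x\cdot e\leq0\})$. If $t=x\cdot e>0$ and $r>0$, then
\[
\P\big[|m(x)-\E m(x)|>r\big]\leq C\exp\left(-\frac{cr^2}{bst}\right).
\]
\end{proposition}

\subsection{Growth and localization}

\begin{lemma}\label{l.local}
Let $S$ be regular, $\omega\in\overline\Omega$, $m=m_\mu(\cdot,S,\omega)$ and $t\geq0$.
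\begin{enumerate}
\item[(a)] For all $x,y$, we have $|m(x)-m(y)|\leq C(b+s|x-y|)$.
\item[(b)] If $m(x)\geq t$, then $\dist(x,\{m\leq t\})\leq C(m(x)-t+b)/s$.
\item[(c)] If $\omega'\in\overline\Omega$ agrees with $\omega$ on $\{m\leq t\}$, then $m_\mu(\cdot,S,\omega')\geq t-Cb$ on $\{m\geq t\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $p=1$ this is the Lipschitz bound. For $p>1$, let $h(1)=0$ and $h'(r)=C_1(s+r^{-1/(p-1)})$. As $h$ is concave, for $r=|x-y|>1$ and large $C_1$ we have
\[
F[h(|\cdot-y|)]\geq-Ch'(r)/r+c_0h'(r)^p\geq\mu.
\]
We have $m\leq m(y)+C$ on $S\cup\overline B_1(y)$. By~(A2), $m\leq m(y)+C+h(|\cdot-y|)$ outside this set. Splitting the integral of $h'$ at $\max\{1,s^{1-p}\}$ gives $h(r)\leq C(b+sr)$.

(b) Let $\rho$ be a mollification of $\dist(\cdot,\{m\leq t\})$ on the scale $\ell$, and put $w:=c_1s(\rho-\ell)$. Then $w\leq0$ on $\{m\leq t\}$, $|Dw|\leq c_1s$ and, by~\eqref{e.b}, $|D^2w|\leq Cc_1s/\ell\leq Cc_1\mu$. Thus $F[w]\leq\mu$ for small $c_1$. By~(A2), $w\leq m-t$ on $\{m>t\}$, which implies (b).

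(c) Every $q$ with $|q|\leq CL_\mu$ satisfies
\[
|q|^2\leq Cb_0\big(\mu+(p-1)|q|^p\big).
\]
For $p\leq2$ this follows from the bound on $q$, and for $p>2$ from $|q|^2\leq s^2+s^{2-p}|q|^p$. For $a\in[0,1]$ we have $a-a^p\geq\min\{1,p-1\}\,a(1-a)$. Using also $|q|\leq C$, we obtain
\begin{equation}\label{e.gain}
(1-a)\mu+(a-a^p)c_0|q|^p\geq c(1-a)\left(\frac a{b_0}+\mu\right)|q|^2.
\end{equation}
Let $a(\cdot)$ vanish on $[t,\infty)$ and solve $a'=-c_1(1-a)(a/b_0+\mu)$ on $(-\infty,t]$. Set $\varphi(r):=\int_0^ra$. Then $0<a<1$ on $(-\infty,t)$ and
\[
t-\varphi(t)=\int_0^t(1-a(r))\,dr\leq\int_0^1\frac{da}{c_1(a/b_0+\mu)}\leq\frac{Cb}{c_1}.
\]
We claim that, for small $c_1$, we have $F[\varphi(m)]\leq\mu$ off $S$ with the coefficients $\omega'$. On $\{m<t\}$ the coefficients agree. There, homogeneity and~\eqref{e.gain} give
\[
F[\varphi(m)]\leq a\mu-(a-a^p)c_0|Dm|^p+C|a'||Dm|^2\leq\mu,
\]
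where $a$ and $a'$ are evaluated at $m$. This computation is made on test functions, which is legitimate since $\varphi$ is smooth with $\varphi'>0$ on $(-\infty,t)$.

Near a point $x$ with $m(x)\geq t$ we have $\varphi(m(y))\geq\varphi(m(x))-Cc_1\mu|y-x|^2$, because $|a'(t-)|=c_1\mu$. A test function touching from above at $x$ thus has zero gradient and Hessian at least $-Cc_1\mu I$. This proves the claim. By~(A2), $\varphi(m)\leq m_\mu(\cdot,S,\omega')$, and (c) follows.
\end{proof}

\subsection{The martingale}

\begin{proof}[Proof of Proposition~\ref{p.fluct}]
Until the last step, $S$ is compact and regular and $m=m_\mu(\cdot,S)$. A \emph{cube} is a closed unit cube with vertices in $\Z^d$.

\emph{Step 1. The exploration.} Let $U_{-1}:=\emptyset$. For $k\geq0$, let $U_k(\omega)$ be the union of $U_{k-1}(\omega)$ and of all the cubes which meet $\{m(\cdot,\omega')\leq kb\}$ for some $\omega'\in\overline\Omega$ agreeing with $\omega$ on $U_{k-1}(\omega)$. In particular $U_0$ is the union of the cubes meeting $S$. We claim that
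\begin{equation}\label{e.sandwich}
\{m\leq kb\}\subseteq U_k\subseteq U_{k+1}\subseteq\{m\leq kb\}+\overline B_{C\ell}.
\end{equation}
The first inclusion follows by taking $\omega'=\omega$. For the last, let $\omega'$ agree with $\omega$ on $U_k$ and put $m'=m(\cdot,\omega')$. By Lemma~\ref{l.local}(c), $\{m'\leq(kb-Cb)_+\}\subseteq\{m\leq kb\}$. By Lemma~\ref{l.local}(b), $\{m'\leq(k+1)b\}$ lies within distance $C\ell$ of the former set. This proves~\eqref{e.sandwich}. By (b) again, each $U_k$ is a finite union of cubes.

For a cube $Q$, the set of $\omega'\in\overline\Omega$ with $\min_Qm(\cdot,\omega')\leq kb$ is compact. So is its image under restriction to a compact set $V\subseteq\Rd$, and the event that $\omega|_V$ belongs to this image is in $\F(V)$. By induction,
\[
\{U_0=V_0,\dots,U_k=V_k\}\in\F(V_k)
\]
for every increasing sequence $(V_j)$ of finite unions of cubes. Let $\G_k$ consist of the events whose intersection with each of these countably many events belongs to the corresponding $\F(V_k)$. Then $(\G_k)$ is a filtration to which $(U_k)$ is adapted.

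\emph{Step 2. Bounded increments.} Fix $x$. With $r_0\geq1$ as in Appendix~\ref{s.app}, write $\widehat V:=V+\overline B_{r_0}$ and $g(V):=\E\,m_\mu(x,\widehat V)$. The variable $m_\mu(x,\widehat V)$ is independent of $\F(V)$, so
\begin{equation}\label{e.indep}
\E\big[m_\mu(x,\widehat U_k)\,\big|\,\G_k\big]=g(U_k).
\end{equation}
By~\eqref{e.sandwich} and Lemma~\ref{l.local}(a), $m\leq kb+Cb$ on $\widehat U_k$, while $m>kb$ outside $\widehat U_k$. Two applications of~(A2) give $0\leq m-kb-m_\mu(\cdot,\widehat U_k)\leq Cb$ outside $\widehat U_k$. Let $k_*$ be the first $k$ with $x\in\widehat U_k$. This is a stopping time, and $|m(x)-k_*b|\leq Cb$. Hence, for every $k$,
\begin{equation}\label{e.dpp}
\big|m(x)-(k\wedge k_*)b-m_\mu(x,\widehat U_k)\big|\leq Cb.
\end{equation}
If $V\subseteq V'\subseteq V+\overline B_{C\ell}$, then $m_\mu(\cdot,\widehat V)\leq Cb$ on $\widehat{V'}$ by Lemma~\ref{l.local}(a). By~(A2), $|g(V)-g(V')|\leq Cb$. Together with \eqref{e.sandwich}--\eqref{e.dpp}, this shows that the martingale $X_k:=\E[m(x)|\G_k]$ satisfies $|X_{k+1}-X_k|\leq Cb$.

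\emph{Step 3. Conclusion.} By Lemma~\ref{l.local}(a), $k_*\leq n:=\lceil C(1+s\dist(x,S)/b)\rceil$. By~\eqref{e.dpp}, $|X_n-m(x)|\leq Cb$. Since $U_0$ is deterministic, also $|X_0-\E m(x)|\leq Cb$. Azuma's inequality yields
\[
\P\big[|m(x)-\E m(x)|>r\big]\leq C\exp\left(-\frac{cr^2}{b(b+s\dist(x,S))}\right).
\]
Take $S=\overline B_j(-je)$ and let $j\to\infty$. By the Lipschitz bound, stability and uniqueness, the solutions converge to the planar one. This proves the proposition when $st\geq b$. When $st<b$ it follows from $0\leq m(x)\leq Cst\leq C\sqrt{bst}$; see~\eqref{e.linear}.
\end{proof}

\section{The mean of the planar metric problem}\label{s.mean}

\subsection{Propagation of influence at an almost bounded speed}
The next result is the main analytic step. The equation is singular where the gradient is small. At such points, however, the diffusion term of a supersolution must be at least of order $\mu$, so a slight change of its weight produces a gain. With an exponential penalization, this gain absorbs the singular error.

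\begin{proposition}\label{p.tilt}
Let $O$ be bounded and open and let $\frac12\mu\leq\mu_1<\mu_2\leq2\mu$. Let $w_1,w_2$ be $L'$-Lipschitz on $\overline O$, one of them being $L'L_\mu$-Lipschitz, with $F[w_1]\leq\mu_1$ and $F[w_2]\geq\mu_2$ in $O$. Let $\psi\in C^2$ satisfy $|D\psi|\leq\beta$ and $|D^2\psi|\leq\beta'$ on a ball containing $O$, where $\beta>0$. There are constants $C_*$ and $C$, depending also on $L'$, such that
\begin{equation}\label{e.gap}
\mu_2-\mu_1\geq C_*\left(\frac{L_\mu}\mu\,\beta\log^2\Big(2+\frac1\beta\Big)+\beta'\right)
\end{equation}
implies
\[
\max_{\overline O}(w_1-w_2-\psi)\leq\max_{\partial O}(w_1-w_2-\psi)+C.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. The penalization.} Put $l:=\log(2+1/\beta)$ and $\delta:=C_1\beta/\mu$. We choose $C_1$ large, and then $C_*$ large. By~\eqref{e.gap} and~\eqref{e.b}, $\beta l^2\leq C\mu/C_*$. We may therefore assume that $\delta l\leq1$ and that $\beta$ and $\beta/\mu$ are small. Define
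\[
\Phi(r):=\beta\delta\big(e^{r/\delta}-1-r/\delta\big).
\]
The function $z\mapsto\Phi(|z|)$ is $C^2$. Its Hessian lies between $0$ and $\Phi''(|z|)I$, and $\Phi''=(\beta+\Phi')/\delta$.

Let $(x,y)$ maximize $w_1(x)-w_2(y)-\psi(x)-\Phi(|x-y|)$ on $\overline O\times\overline O$. If $x$ or $y$ belongs to $\partial O$, the conclusion follows from the Lipschitz bounds, since $\sup_{r\geq0}(Cr-\Phi(r))\leq C\delta l\leq C$. We show that $x,y\in O$ is impossible.

Let $r:=|x-y|$, let $q$ be the gradient of $\Phi(|\cdot|)$ at $x-y$, and put $q_1:=q+D\psi(x)$. Then
\begin{equation}\label{e.qr}
|q|\leq CL_\mu,\qquad r=\delta\log(1+|q|/\beta)\leq C\delta l,\qquad\gamma:=\Phi''(r)=\frac{\beta+|q|}\delta.
\end{equation}
By~\cite[Theorem 3.2]{CIL}, there are symmetric matrices $X,Y$ such that $(q_1,X+D^2\psi(x))\in\overline J^{2,+}w_1(x)$, $(q,Y)\in\overline J^{2,-}w_2(y)$ and
\begin{equation}\label{e.matrix}
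Xz\cdot z-Yz'\cdot z'\leq3\gamma|z-z'|^2\qquad\text{for all }z,z'\in\Rd.
\end{equation}

\emph{Step 2. A lower bound for the gradient.} Since $Y\geq-3\gamma I$, the inequality for $w_2$ gives $\mu/2\leq C\gamma+C_0|q|^p$. If $|q|\leq2\beta$, the right side is at most $C\mu/C_1+C\beta<\mu/2$. Therefore
\[
\vartheta:=\beta/|q|\leq\tfrac12,\qquad\gamma\leq2|q|/\delta,\qquad\gamma\vartheta\leq2\mu/C_1.
\]
In particular $q,q_1\neq0$. Set $a_1:=-\tr(A(q_1,x)X)$ and $a_2:=-\tr(A(q,y)Y)$, so that
\begin{equation}\label{e.two}
a_1+H(q_1,x)\leq\mu_1+C\beta',\qquad a_2+H(q,y)\geq\mu_2.
\end{equation}

\emph{Step 3. The diffusion terms.} We have $|\sigma(q_1,x)-\sigma(q,y)|\leq C(r+\vartheta)$. For $k\in\{1,1+\vartheta\}$, apply~\eqref{e.matrix} to corresponding columns of $\sigma(q_1,x)$ and $k\sigma(q,y)$ and sum. This gives
\[
k^2a_2-a_1\leq C\gamma(r^2+\vartheta^2)\leq C\gamma r^2+C\vartheta\mu/C_1.
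\]
If $a_2\geq\mu/4$, take $k=1+\vartheta$. Then $k^2a_2\geq a_2+\vartheta\mu/2$, which absorbs the last term when $C_1$ is large. If $a_2<\mu/4$, then $H(q,y)\geq\mu/4$ by~\eqref{e.two}. Thus $|q|\geq cs$ and $\vartheta\mu\leq C\beta$, and we take $k=1$. In both cases, by~\eqref{e.qr},
\[
a_2-a_1\leq C\gamma r^2+C\beta\leq C(L_\mu\delta l^2+\beta).
\]
Also $|H(q,y)-H(q_1,x)|\leq C(r|q|^p+\beta)\leq C(L_\mu\delta l+\beta)$. Subtracting the inequalities~\eqref{e.two}, we find $\mu_2-\mu_1\leq CC_1\mu^{-1}L_\mu\beta l^2+C\beta'$. This contradicts~\eqref{e.gap} for large $C_*$.
\end{proof}

\subsection{Approximate additivity}
Fix $|e|=1$ and let $m=m_\mu(\cdot,\{x\cdot e\leq0\})$. By stationarity, $\E m(x)=a(x\cdot e)$ for some function $a\geq0$. Put
\[
\Delta(t):=1+\big(bst\log(2+t+1/\mu)\big)^{1/2}.
\]

\begin{lemma}\label{l.mean}
There is $\overline m_\mu(e)$ such that $|a(t)-\overline m_\mu(e)t|\leq C\Delta(t)$ for all $t>0$.
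\end{lemma}

\begin{proof}
Let $0<t'\leq t$, $x_1:=(t+t')e$ and $m':=m_\mu(\cdot,\{x\cdot e\leq t\})$. By~(A2) and~\eqref{e.linear}, $0\leq m-m'\leq Ct$ on $\{x\cdot e\geq t\}$, and $a(t)\leq Ct$. Set
\[
n:=2+t+1/\mu,\qquad\psi(x):=c_1n^{-4}\langle x-x_1\rangle,\qquad O:=\{x\cdot e>t\}\cap B_{C_1n^5}(x_1).
\]
Let $Z$ be the supremum of $|m-a(t)|$ over the flat part of $\partial O$. Proposition~\ref{p.fluct}, a union bound over a unit grid and the Lipschitz estimate give $\E Z\leq C\Delta(t)$.

Apply Proposition~\ref{p.tilt} to the pairs $((1-\frac1n)m,m')$ and $((1-\frac1n)m',m)$, with $\mu_1=(1-\frac1n)\mu$ and $\mu_2=\mu$. Condition~\eqref{e.gap} holds for small $c_1$, because $\mu/n\geq n^{-2}$ and $L_\mu/\mu\leq n$. For large $C_1$ we have $\psi\geq Ct$ on the curved part of $\partial O$. The two boundary maxima are therefore at most $a(t)+Z$ and $-a(t)+Z$, respectively. Since $m(x_1),m'(x_1)\leq Cn$, we get $|m(x_1)-m'(x_1)-a(t)|\leq Z+C$. Taking expectations,
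\begin{equation}\label{e.add}
|a(t+t')-a(t)-a(t')|\leq C\Delta(t).
\end{equation}
We have $\sum_{k\geq0}2^{-k}\Delta(2^kt)\leq C\Delta(t)$. Hence $\bar a(t):=\lim_k2^{-k}a(2^kt)$ exists and $|a(t)-\bar a(t)|\leq C\Delta(t)$. By~\eqref{e.add}, $\bar a$ is additive. Being nonnegative, it is linear.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.planar}]
For $\nu\leq\mu$, comparison and homogeneity give $m_\nu\leq m_\mu\leq(\mu/\nu)m_\nu$. So $\mu\mapsto\overline m_\mu(e)$ is continuous and nondecreasing, and by~\eqref{e.linear} it lies between $(\mu/C_0)^{1/p}$ and $(\mu/c_0)^{1/p}$. As in~\cite{AC}, set $\Hb(0):=0$ and
\[
\Hb(te):=\inf\{\mu>0:\overline m_\mu(e)>t\}\qquad(t>0).
\]
Then $\overline m_{\Hb(te)}(e)=t$, which gives the bounds on $\Hb$. The oscillation estimate follows from stationarity, Lemma~\ref{l.mean}, the Lipschitz bound, and Proposition~\ref{p.fluct} applied with $r=C\sqrt{bsR\lambda}$ at the $O(R^d)$ points of a unit grid.
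\end{proof}

\section{The time-dependent problem}\label{s.time}

We compare time-dependent solutions directly with those of the planar metric problem. The following lemma is deterministic.

\begin{lemma}\label{l.flat}
Let $K\geq1$, $R,T>0$ and $c_0|\xi|^p\leq\mu$. Let $m$ be a $CL_\mu$-Lipschitz solution of $F[m]=\mu$ in $B_R$ with $\osc_{B_R}(m-\xi\cdot x)\leq K$. Put
\[
\mathcal E:=\frac{VK}R+\frac K{R^2}+\frac KT,\qquad
V:=\begin{cases}s^{p-1}&\text{in \textup{(S)}},\\ \mu^{-1}L_\mu\log^2(2+R/K)&\text{in \textup{(G)} and \textup{(Q)}}.\end{cases}
\]
Let $v$ be an $L$-Lipschitz solution of $\partial_tv+F[v]=0$ on $B_R\times[-T,0]$ with $v(0,0)=0$ and, for one choice of sign, $\pm(v-\xi\cdot x-\tau t)\leq K$. If $\mathcal E\leq c\mu$, then $\pm(\tau+\mu)\leq C\mathcal E$.
\end{lemma}

\begin{proof}
Normalize $m(0)=0$, so that $|m-\xi\cdot x|\leq K$. Let $\psi:=C_1K|x|^2/R^2$ and $E:=C_2\mathcal E$. We choose $C_1$ large, then $C_2\geq C_1$ large, and then $c$ small; in particular $E\leq\mu/2$. Suppose that $\pm(\tau+\mu)>2E$.

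\emph{Step 1. Elimination of time.} For the upper sign, put
\[
w(x):=\max_{-T\leq t\leq0}\big(v(x,t)+(\mu-E)t\big).
\]
The maximized quantity is at most $\xi\cdot x+K-E|t|$. Thus $w\leq\xi\cdot x+K$. On the open set $O:=\{x\in B_R:w(x)>\xi\cdot x+K-ET\}$ the maximum is attained only at times $t>-T$. The equation for $v$ then gives $F[w]\leq\mu-E$ in $O$.

For the lower sign, put $w(x):=\min_t(v(x,t)+(\mu+E)t)$ and $O:=\{x\in B_R:w(x)<\xi\cdot x-K+ET\}$. In the same way, $w\geq\xi\cdot x-K$, and $F[w]\geq\mu+E$ in $O$.

In both cases $w$ is $L$-Lipschitz and $\pm w(0)\geq0$. Since $ET\geq C_1K$, we have $0\in O$ and
\begin{equation}\label{e.bdry}
\pm(w-m)-\psi\geq0\ \text{ at }0,\qquad\pm(w-m)-\psi\leq(2-C_1)K\ \text{ on }\partial O.
\end{equation}

\emph{Step 2. Cases \textup{(G)} and \textup{(Q)}.} Apply Proposition~\ref{p.tilt} to $(w,m)$ or to $(m,w)$, with $\beta=2C_1K/R$ and $\beta'=CC_1K/R^2$. Condition~\eqref{e.gap} holds for large $C_2$. Since $K\geq1$, the conclusion contradicts~\eqref{e.bdry} for large $C_1$.

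\emph{Step 3. Case \textup{(S)}.} Let $\theta:=K/(sR)\leq\mathcal E/\mu\leq c$ and $m^\pm:=m\pm\theta(m-\xi\cdot x)\pm\psi$. In this step $C$ may depend on $C_1$. We have $|Dm^\pm-(1\pm\theta)Dm|\leq C\theta s$. As the diffusion is linear, homogeneity gives, in the viscosity sense,
\begin{align*}
\pm\big(F[m^\pm]-\mu\big)&\geq C^{-1}(p-1)\theta|Dm|^p-C\theta s(|Dm|+s)^{p-1}-CK/R^2\\
&\geq-C\theta\mu-CK/R^2\geq-E.
\end{align*}
The second inequality is trivial if $p=1$ and follows from Young's inequality if $p>1$. By~(A3), $\pm(w-m^\pm)$ attains its maximum on $\partial O$. Since $|\theta(m-\xi\cdot x)|\leq K$, this contradicts~\eqref{e.bdry}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.modulus}]
By the growth bound on $\Hb$ we may assume that $\xi,\xi'\neq0$, and by symmetry that $\mu:=\Hb(\xi)\geq\mu':=\Hb(\xi')$. For each large $R$, Proposition~\ref{p.planar} gives a realization in which the corresponding solutions $m,m'$ differ from their planes by an oscillation at most $rR$ on $B_R$. Apply Lemma~\ref{l.flat} to $v=m'-m'(0)-\mu't$, with $K=2rR$ and $T=R^2$. We obtain $\mu-\mu'\leq C\mathcal E$, and this is trivially true also when $\mathcal E>c\mu$. Letting $R\to\infty$ gives $\mu-\mu'\leq CVr$. This settles (S) and (G). In (Q) we get
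\[
\mu-\mu'\leq\min\{\mu,\,C\mu^{-1}r\log^2(2+1/r)\}\leq Cr^{1/2}\log(2+1/r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.consist}]
\emph{Step 1. The event.} Let $\Xi$ be the set of $\xi'\in N^{-3}\Z^d$ with $|\xi'|\leq L+\sqrt d$ and $\Hb(\xi')\geq1/N$. Apply Proposition~\ref{p.planar}, with $C\lambda$ in place of $\lambda$, to all $\xi'\in\Xi$ and all balls with center in $\Z^d\cap B_{CN^3}$ and integer radius at most $CN$. There are at most $CN^C$ choices. So with probability at least $1-e^{-\lambda}$, for all $\xi'\in\Xi$, $|x_0|\leq N^3$ and $1\leq R\leq CN$, there is a $CL_\mu$-Lipschitz solution of $F[m]=\mu:=\Hb(\xi')$ in $B_R(x_0)$ with
\begin{equation}\label{e.good}
\osc_{B_R(x_0)}(m-\xi'\cdot x)\leq C\big(1+\sqrt{bsR\lambda}\big).
\end{equation}

\emph{Step 2. Small slopes.} Note that $\eta\geq\kappa\geq1/N$. Testing the equation with the paraboloid gives $\pm\tau\leq C\kappa+C_0|\xi|^p$. Hence $\pm(\tau+\Hb(\xi))\leq C(\kappa+\Hb(\xi))$, and we may assume that $\Hb(\xi)\geq2C_1\eta$, where $C_1$ is large. By~\eqref{e.modulus} there is then $\xi'\in\Xi$ with $|\xi-\xi'|\leq CN^{-3}$ such that $\mu:=\Hb(\xi')$ satisfies $|\mu-\Hb(\xi)|\leq C/N$ and $\mu\geq C_1\eta$.

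\emph{Step 3. The scales.} Choose
\[
\begin{array}{lll}
T:=\lambda^{1/3}\kappa^{-2/3},&R:=s^{p-1}T&\text{in (S)},\\[2pt]
T:=\lambda^{1/3}\kappa^{-2/3},&R:=T&\text{in (G)},\\[2pt]
T:=(\lambda/\eta)^{1/3}\kappa^{-2/3},&R:=T&\text{in (Q)}.
\end{array}
\]
Then $\kappa T$ equals $\eta$, $\eta/\Lambda^2$ and $\eta^2/\Lambda^2$, respectively. In particular $T\leq\eta/\kappa\leq N$. In (S) we have $T=\lambda/\eta^2$ and $s^{p-1}\geq c\mu\geq\eta$, so $R^2\geq T$. Thus in all cases $1\leq T\leq R^2$ and $R\leq CT$.

By~\eqref{e.b}, $bsR\leq CT$ in (S) and (G), and $bsR\leq CT/\eta$ in (Q). The right side of~\eqref{e.good} is therefore at most $C\kappa T^2$. The hypothesis on $v$ and the bound $|\xi-\xi'|R\leq C$ show that, after a translation, we are in the setting of Lemma~\ref{l.flat} with slope $\xi'$ and $K:=C\kappa T^2$.

The quantity $\mathcal E$ is at most $C\kappa T$ in (S), $C\Lambda^2\kappa T$ in (G), and $C\Lambda^2\kappa T/\eta$ in (Q). So $\mathcal E\leq C\eta$, with $C$ independent of $C_1$, and $\mathcal E\leq c\mu$ once $C_1$ is large. The lemma gives $\pm(\tau+\mu)\leq C\eta$, which completes the proof.
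\end{proof}

\section{A slowly homogenizing geometric motion}\label{s.lower}

We prove Theorem~\ref{t.lower}. The medium contains two interlaced random networks. As the slope of a flat front varies along a segment, the networks take turns, with a short period $2\delta$, in letting the front advance at full speed. A flat front uses the appropriate network, so it does not feel this oscillation. A front with a corner contains many slopes, and we show that it loses a speed of order $\delta$ for a time of order $\delta^{-3}$.

Write $x=(z,y,h)\in\R\times\R^{d-2}\times\R$ and $\xi=(\xi_z,\xi_y,\xi_h)$. Constants in this section depend only on $d$. We build a medium with a finite range of dependence $D'$ and rescale it at the end.

\subsection{Two networks}
Let $D:=5+\sqrt d$ and let $\Pi^+,\Pi^-$ be independent Poisson processes on $\Rd$ of intensity $\iota$. To points $a,a'$ of the same process with $|a-a'|\leq D$ and $a_h-a'_h\geq1$ we attach the strip
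\[
\Sigma(a,a'):=\big\{(z,y,h):|z-a_z|\leq D,\ (y,h)\in[(a_y,a_h),(a'_y,a'_h)]\big\}.
\]
Let $\Gamma^\pm$ be the union of the strips of $\Pi^\pm$. Segments in general position in $\R^{d-1}$ do not meet, since $d\geq4$. Hence the closed sets $\Gamma^+$ and $\Gamma^-$ are almost surely disjoint.

For $r\in(0,1)$, let $\chi$ be the convolution of $\mathbf 1_{\Gamma^++B_{2r}}-\mathbf 1_{\Gamma^-+B_{2r}}$ with a standard mollifier supported in $B_r$. This field is smooth and stationary, has a finite range of dependence, and satisfies $|\chi|\leq1$ and $|D\chi|\leq C/r$.

\begin{lemma}\label{l.net}
For suitable $\iota$ and $r$, almost surely there are points $a^\pm_{ij}\in\Pi^\pm$, $(i,j)\in\Z^2$, with $z$-coordinate in $[i,i+1)$ and $h$-coordinate in $[2j,2j+1)$, which have the following property. If $|i-i'|\leq2$, the strip $\Sigma(a^\pm_{ij},a^\pm_{i',j-1})$ is defined, and $\chi=\pm1$ on its $r$-neighborhood.
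\end{lemma}

\begin{proof}
Let $Q_{ijk}:=(i,ke_1,2j)+[0,1)^d$, with $e_1$ the first basis vector of $\R^{d-2}$. Call $(i,j,k)\in\Z^3$ good if $Q_{ijk}$ meets both $\Pi^+$ and $\Pi^-$, and the parts of $\Gamma^+$ and $\Gamma^-$ within distance $3D$ of $Q_{ijk}$ are more than $4r$ apart. The range of dependence of these events does not depend on $\iota$ or $r$. Their probability is as close to $1$ as we wish if $\iota$ is large and then $r$ is small.

By~\cite{LSS}, such a field stochastically dominates independent site percolation with a parameter as close to $1$ as we wish. By~\cite{DDGHS}, in independent site percolation on $\Z^3$ with parameter close to $1$ there is almost surely a function $k:\Z^2\to\Z$, changing by at most $1$ between neighbors, whose graph consists of open sites. So there is such a function whose graph is good. Choose $a^\pm_{ij}\in\Pi^\pm\cap Q_{i,j,k(i,j)}$.

For $|i-i'|\leq2$, the points $a^\pm_{ij}$ and $a^\pm_{i',j-1}$ are at distance at most $\sqrt{17}+\sqrt d\leq D$, and their heights differ by a number in $(1,3)$. Their strip lies within $2D$ of a good cube, so it is more than $4r$ away from $\Gamma^\mp$. The claim follows.
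\end{proof}

\subsection{The Hamiltonian}
For $n\geq n_0$, with $n_0$ large, put
\[
\rho_n:=4^{-n},\qquad\zeta_n:=8\rho_n,\qquad\delta_n:=\frac{\rho_n}{2J_n},\qquad\chi_n(z,y,h):=\chi(z,y/\rho_n,h).
\]
The integers $J_n\geq8$ will be chosen last, and no constant depends on them. Fix a smooth $\varphi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
\begin{multline*}
W_n(\zeta,x):=\varphi\Big(\frac{\zeta-\zeta_n}{\rho_n}\Big)\left[\rho_n^2\big(1-\chi_n(x)^2\big)+\rho_n\delta_n\Big(\chi_n(x)\cos\frac{\pi(\zeta-\zeta_n)}{\delta_n}\Big)_+^2\right]\\
-\delta_n^2\,\varphi\Big(\frac{\zeta-\zeta_n}{2\rho_n}\Big).
\end{multline*}
The function $W_n$ is supported in $4\rho_n\leq\zeta\leq12\rho_n$. These intervals are disjoint, and $\|W_n\|_{C^1}\leq C\rho_n$. So $W:=\sum_nW_n$ is $C^1$, with $|W|,|\partial_\zeta W|,|D_xW|\leq\frac14$. For $q\in\R^{d-2}$, let
\[
f(q):=\sum_n2D\rho_n\Big(\sqrt{|q|^2+\delta_n^4}-\delta_n^2\Big).
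\]
Then $f$ is $C^1$, nonnegative and $1$-Lipschitz, $f(0)=0$, and $f(q)\geq2D\rho_n|q|-\delta_n^2$ for each $n$.

Choose a norm $\|\cdot\|$, smooth away from the origin, with $\|\xi\|\geq|\xi_h|$ everywhere and $\|\xi\|=\xi_h$ when $|(\xi_z,\xi_y)|\leq2\xi_h$. Set $\sigma:=0$ and
\[
H(\xi,x):=\|\xi\|\left(1+f\Big(\frac{\xi_y}{\|\xi\|}\Big)-W\Big(\frac{\xi_z}{\|\xi\|},x\Big)\right).
\]
This satisfies the structural assumptions of Section~\ref{s.assume} with $p=1$. Condition (LS) holds with $\theta_0=\kappa_0=\frac14$, because $\sigma=0$. The law of $H(\xi,D'x)$ is admissible, so Theorem~\ref{t.upper} applies. By coercivity, solutions with Lipschitz initial data are globally Lipschitz.

\subsection{Flat fronts are fast}

\begin{lemma}\label{l.fast}
We have $\Hb(\zeta,0,1)\geq1$ for $|\zeta|\leq1$.
\end{lemma}

\begin{proof}
Let $v$ solve $\partial_tv+H(Dv,x)=0$ with $v(x,0)=h+\zeta z$, and put $w:=v-h-\zeta z+t$. By Theorem~\ref{t.upper}, almost surely $w(x,t)/t\to1-\Hb(\zeta,0,1)$ for every $x$. It suffices to find a point at which $w\leq0$ for all times. If $|\zeta-\zeta_n|>2\rho_n$ for all $n$, then $W(\zeta,\cdot)\leq0$, and $w\leq0$ by comparison.

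Suppose that $|\zeta-\zeta_n|\leq2\rho_n$. Choose the sign so that $\pm\cos(\pi(\zeta-\zeta_n)/\delta_n)\leq0$. Where $\chi_n=\pm1$ we have $W(\zeta,x)=-\delta_n^2$. At these points, for every $\xi$,
\begin{align*}
H(\xi,x)&\geq\|\xi\|+2D\rho_n|\xi_y|-\tfrac14\big|\xi_z-\zeta\|\xi\|\big|\\
&\geq\xi_h+2D\rho_n|\xi_y|-\tfrac14|\xi_z-\zeta\xi_h|.
\end{align*}
Let $a_{ij}$ and $\Sigma$ now denote the images of the points and strips of Lemma~\ref{l.net}, for this sign, under $y\mapsto\rho_ny$. Each strip is spanned by $e_z=(1,0,0)$ and a vector $\nu=(0,\nu_y,1)$ with $|\nu_y|\leq D\rho_n$. In its $r\rho_n$-neighborhood, the last display implies
\[
\partial_tw+\nu\cdot Dw-\tfrac14|\nu\cdot Dw|-\tfrac14|\partial_zw|\leq0.
\]
This Hamiltonian is the minimum of $\gamma\cdot Dw$ over the rectangle $\mathcal C$ of vectors $\gamma=k\nu+k'e_z$ with $|k-1|,|k'|\leq\frac14$. The Hopf--Lax formula and finite speed of propagation give a constant $\tau_0>0$ such that, for $x$ in the strip and $0<\tau\leq\min\{\tau_0,t\}$,
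\begin{equation}\label{e.step}
w(x,t)\leq\max_{\gamma\in\mathcal C}w(x-\tau\gamma,t-\tau).
\end{equation}
Each such step stays in the plane of the strip and lowers $h$. It changes $z$ by at most one third of the change in $h$.

Say that $x$ is \emph{at} $(i,j)$ if its $(y,h)$-coordinates are those of $a_{ij}$ and $|z-i|\leq2$. From such a point, put $i':=\lfloor z\rfloor$ and iterate~\eqref{e.step} along $\Sigma(a_{ij},a_{i',j-1})$. At each step take $\tau$ to be the least of $\tau_0$, the remaining time, and half the remaining height. The total change in $z$ is at most $1$, so we stay in the strip. By continuity, in the limit we reach either time $0$ or a point at $(i',j-1)$, and $w$ has not decreased. Crossing a strip takes time at least $\frac45$. Starting from $(a_{00},t)$, we therefore reach time $0$ after finitely many strips. Hence $w(a_{00},t)\leq0$.
\end{proof}

\subsection{A corner is slow}

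\begin{lemma}\label{l.slow}
Let $v$ solve $\partial_tv+H(Dv,x)=0$ with $v(x,0)=h+|z|$, and put $T_n:=\rho_n^5\delta_n^{-3}$. In every realization, $v(0,T_n)\geq-T_n+\frac18\rho_n\delta_nT_n$.
\end{lemma}

\begin{proof}
We drop the index $n$ from $\rho,\delta,J,T$, and note that $\rho\delta T=4J^2\rho^4$. Let $\Theta:\R\to[-1,1]$ be smooth, with $\Theta(t)=\pm1$ for $\pm t\geq\frac12$. Then $\phi:=\Theta(\chi_n)$ satisfies $|D\phi|\leq C/\rho$. For integers $|k|\leq J$, put
\[
w_k(x,t):=h+(\zeta_n+k\delta)z-(1+\delta^2)t+\frac{\rho\delta}4\Big(1-\frac{k^2}{J^2}\Big)t+\rho^4\big((-1)^k\phi(x)-1\big).
\]
We claim that $w:=\max_kw_k$ is a subsolution for $0<t\leq T$. It suffices to check that $\partial_tw_k+H(Dw_k,x)\leq0$ wherever $w_k=w$. There are three cases.

\emph{Case 1: $|\chi_n|<\frac12$.} We have $Dw_k=(\zeta_n+k\delta,0,1)+O(\rho^3)$ and $|k\delta|\leq\rho/2$. Both cutoffs in $W_n$ equal $1$ at this gradient, and so
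\[
\partial_tw_k+H\leq\tfrac14\rho\delta+C\rho^3-\tfrac34\rho^2\leq0.
\]

In the other two cases $D\phi=0$, and therefore
\begin{equation}\label{e.cases}
\partial_tw_k+H=\frac{\rho\delta}4\Big(1-\frac{k^2}{J^2}\Big)-\rho^2(1-\chi_n^2)-\rho\delta\big((-1)^k\chi_n\big)_+^2.
\end{equation}

\emph{Case 2: $(-1)^k\chi_n\geq\frac12$.} The last term of~\eqref{e.cases} is at most $-\rho\delta/4$, so the sum is nonpositive.

\emph{Case 3: $(-1)^k\chi_n\leq-\frac12$.} If $|k|=J$, then~\eqref{e.cases} is nonpositive. If $|k|<J$, then $w_k<w$ at this point, because
\[
\tfrac12(w_{k+1}+w_{k-1})-w_k=2\rho^4-\frac{\rho\delta t}{4J^2}\geq\rho^4.
\]

This proves the claim. Since $w(x,0)\leq h+|z|$, comparison gives
\[
v(0,T)\geq w_0(0,T)\geq-T+\big(\tfrac14\rho\delta-\delta^2\big)T-2\rho^4\geq-T+\tfrac18\rho\delta T.
\]
Here we used $\delta\leq\rho/16$ and $\rho^4\leq\rho\delta T/256$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.lower}]
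Let $\P$ be the law of $(0,H(\xi,D'x))$, and put $\ep_n:=D'/T_n$. The rescaling does not change $\Hb$. By Lemma~\ref{l.fast}, $h+|z|-t$ is a supersolution of~\eqref{e.hom}, so $u(0,1)\leq-1$. With $v$ as in Lemma~\ref{l.slow}, we have $u^{\ep_n}(0,1)=v(0,T_n)/T_n$. Therefore
\[
u^{\ep_n}(0,1)-u(0,1)\geq\tfrac18\rho_n\delta_n=\tfrac18\rho_n^{8/3}(\ep_n/D')^{1/3}.
\]
For fixed $n$, we have $\ep_n\to0$ as $J_n\to\infty$. Choose $J_n$ so large that $\ep_n\leq1/n$ and $\varpi(\ep_n)\leq\frac18\rho_n^{8/3}(D')^{-1/3}$.
\end{proof}

\appendix

\section{Known facts about the metric problem}\label{s.app}

Let $\overline\Omega$ be the closure of $\Omega$ under locally uniform convergence. It is compact by the Arzel\`a--Ascoli theorem. Fix $r_0\geq1$, depending only on the data, with $c_0r_0\geq2\sup_\Omega\|\tr A\|_\infty$. We call a nonempty closed set \emph{regular} if it is a union of closed balls of radius $r_0$. (Unit balls are used in~\cite{AC}. The larger radius ensures that the radial barrier in the proof of Theorem~A.6 there is a supersolution also when $p=1$.) For coefficients in $\overline\Omega$ and $\mu>0$, the following statements are Theorem~A.6 and Propositions~A.4 and~A.5 of~\cite{AC}.

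\begin{itemize}
\item[(A1)] For regular $S$, the problem $F[m]=\mu$ in $\Rd\setminus S$, $m=0$ on $S$, has a unique nonnegative Lipschitz solution $m_\mu(\cdot,S)$. Its Lipschitz constant depends only on the data and an upper bound for $\mu$.
\item[(A2)] Let $S$ be nonempty and closed. If $w_1$ is a globally Lipschitz subsolution of $F=\mu$ off $S$ with $w_1\leq0$ on $\partial S$, and $w_2$ is a nonnegative supersolution there, then $w_1\leq w_2$ off $S$.
\item[(A3)] If $w_1,w_2$ are a Lipschitz subsolution and supersolution of $F=\mu$ in a bounded open set, then $w_1-w_2$ attains its maximum on the boundary.
\end{itemize}

We use several immediate consequences. If $p=1$, then $m_\mu=\mu m_1$, so in all cases the Lipschitz constant is at most $CL_\mu$. A supersolution has no local minimum, so $\{m_\mu(\cdot,S)\leq0\}=S$. By stability and uniqueness, $m_\mu(\cdot,S,\omega)$ depends continuously on $\omega\in\overline\Omega$, and only on the restriction of $\omega$ to $\overline{\Rd\setminus S}$. It is thus measurable with respect to that restriction. Finally, comparison with linear functions gives, for $|e|=1$ and $x\cdot e\geq0$,
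\begin{equation}\label{e.linear}
(\mu/C_0)^{1/p}\,x\cdot e\leq m_\mu\big(x,\{y:y\cdot e\leq0\}\big)\leq(\mu/c_0)^{1/p}\,x\cdot e.
\end{equation}

\end{document}
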